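\documentclass[a4paper]{book}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Problem}{Problem}[section]
\newtheorem{Remark}{Remark}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\EE}{\mathbb E}
\begin{document}
\title{Ergodicity of the 2D Euler Equation\\ with One Random Phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\numberwithin{equation}{section}
\tableofcontents

\chapter{Introduction}

We continue the study of the equilibrium ensembles of an ideal fluid, due to
Kraichnan \cite{kra} for truncated equations and to Albeverio and coauthors
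\cite{arh,ac} for the full one. We prove the ergodic hypothesis for the
untruncated 2D Euler equation perturbed by an arbitrarily weak conservative
noise which acts on a single Fourier mode.

Consider any flat two-dimensional torus, let $\Gamma\subset\mathbb R^2$ be its
lattice of wave vectors, and put $\Gamma_*:=\Gamma\setminus\{0\}$. Write the
vorticity as $\omega(z)=\sum_{q\in\Gamma_*}\omega_qe^{iq\cdot z}$, with
$\omega_{-q}=\overline{\omega_q}$, and fix $k\in\Gamma_*$. Our system is
\begin{align}
d\omega_q&=B_q(\omega)\,dt,\qquad q\ne\pm k;\label{euler}\\
d\omega_k&=B_k(\omega)\,dt+i\sqrt{2\gamma}\,\omega_k\circ dW.\label{phase}
\end{align}
Here $B_q(\omega)$ is the $q$-th Fourier coefficient of the \emph{transport
term} $-u\cdot\nabla\omega$, where $u=\nabla^\bot\Delta^{-1}\omega$ is the
\emph{velocity}; $W$ is a real Brownian motion; and $\gamma>0$ is the
\emph{strength of the noise}. This \emph{phase noise} only turns the complex
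number $\omega_k$, so it changes the energy of no mode. There is no viscosity
and no friction. We also treat the \emph{heat bath}, in which \eqref{phase} is
replaced by
\begin{equation}\label{bath}
d\omega_k=B_k(\omega)\,dt-\gamma\omega_k\,dt+\sqrt{2\gamma}\,dW^{\mathbb C},
\end{equation}
where $W^{\mathbb C}$ is a complex Brownian motion with
$\EE|W^{\mathbb C}(t)|^2=t$.

The reference measure is the \emph{enstrophy measure} $\mu$, under which
$\omega$ is a white noise. The \emph{renormalized energy}
\begin{equation}\label{energy}
\cE:=\frac12\sum_{q\in\Gamma_*}\frac{|\omega_q|^2-1}{|q|^2}
\end{equation}
is finite $\mu$-almost everywhere \cite{arh}, and the conditional laws
$\mu_E:=\mu(\,\cdot\mid\cE=E)$ are the \emph{microcanonical measures}.
Stationary solutions of the Euler equation with law $\mu$ were constructed in
\cite{ac} and \cite{fla}; for the measures conditioned on the energy see
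\cite{cip} and \cite{fl}. Uniqueness of these solutions is not known. The
\emph{ergodic hypothesis} says that time averages along a solution of energy
$E$ are given by $\mu_E$; its place in the physical theory is discussed in
\cite{bv}. For infinite particle systems it is customary to study this
hypothesis after adding a weak conservative noise \cite{ovy,ffl}, which in
those works acts throughout the system.

The ergodic theorems that we know for two-dimensional fluids are of two kinds.
In those of the first kind every mode is damped. This is the case of the
Navier--Stokes equation with space-time white noise, which preserves $\mu$
\cite{dpd,deb}. It is also the case of the Navier--Stokes equation with noise on
a few wave vectors which generate the lattice and are not all of the same
length \cite{em,hm}, and of the equations with fractional dissipation
\cite{cgv} or strong friction \cite{bfz}. Those of the second kind are
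conservative, but concern a Galerkin truncation in which every triad of modes
is randomized \cite{amm}. As far as we know, the ergodic hypothesis has not been
proved for any energy-conserving perturbation of the full equation, not even for
a noise acting on all the modes.

In Chapter \ref{Ch:Sol} we define stationary solutions by a forward and a
backward martingale problem, following Gubinelli and Jara \cite{gj}. We show
that they exist and that, for the phase noise, they all conserve $\cE$.

In Chapter \ref{Ch:Sat} we prove a saturation theorem, which involves no noise.
It implies that an infinitesimally invariant density $h\in L^2(\mu)$ of the Euler
equation which does not depend on the phase of one mode is a function of $\cE$.
The idea of passing from a few modes to all of them through brackets with the
quadratic term is that of \cite{em,as,hm}. In its usual form it gives nothing
here: one wave vector does not interact with itself, and the phase noise
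provides no constant vector field. We bring in the missing directions from
infinite frequency instead.

In Chapter \ref{Ch:Mix} we prove the main result, Theorem \ref{main}.
\emph{For every flat torus, every $k\in\Gamma_*$, every $\gamma>0$, every
stationary solution of \eqref{euler}--\eqref{phase} with law $\mu$ and every
$F\in L^2(\mu)$,}
$$
\frac1T\int_0^TF(\omega(t))\,dt\longrightarrow\int F\,d\mu_{\cE(\omega(0))}
\qquad\text{\emph{almost surely.}}
$$
Moreover the deviation of $F$ from its microcanonical mean has absolutely
continuous spectrum, so its correlations decay. For the heat bath the same is
true with $\mu$ in the place of $\mu_{\cE(\omega(0))}$.

Chapter \ref{Ch:Cor} contains two corollaries. The first is an ergodic theorem
for the Galerkin approximations, as time and truncation go to infinity in any
manner. The second concerns $\gamma=0$. We do not prove the ergodic hypothesis
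for the equation without noise, but we show that it is equivalent to the
randomness of the phase of one mode.

\chapter{Stationary Solutions.}\label{Ch:Sol}

In this chapter the value $\gamma=0$ is allowed.

\section{The Spaces.}

The state space is
$$
\cX:=\{(\omega_q)_{q\in\Gamma_*}\in\mathbb C^{\Gamma_*}\mid
\omega_{-q}=\overline{\omega_q}\},
$$
with the product topology. Under $\mu$ the variables $\omega_q$, one for each
pair $\pm q$, are independent standard complex Gaussians, with
$\int|\omega_q|^2d\mu=1$. So $|\omega_q|^2$ is exponential with mean $1$. Since
$\sum|q|^{-4}<\infty$, the series \eqref{energy} converges in $L^2(\mu)$ and,
for any enumeration of the pairs $\pm q$, almost everywhere.

Functions are complex valued. We denote by $\cP$ the algebra of polynomials in
finitely many $\omega_q$, and by $\partial_q$ its derivation given by
$\partial_q\omega_p=\delta_{pq}$. We use two standard facts \cite{jan}: $\cP$ is
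dense in $L^2(\mu)$, and on polynomials of degree at most $d$ all the norms of
$L^s(\mu)$, $2\le s<\infty$, are equivalent, with constants depending only on $d$
and $s$.

The operator
$$
R_q:=\omega_q\partial_q-\omega_{-q}\partial_{-q}
$$
generates, up to the factor $i$, the rotation of the phase of $\omega_q$. Every
monomial is an eigenvector of $R_q$, and we call the eigenvalue its
\emph{$q$-weight}. Thus $R_q\cP$ is the span of the monomials of nonzero
$q$-weight.

\section{The Operators $\cB$ and $\cS$.}

\subsection{The Operator $\cB$.}

With $\nabla^\bot=(-\partial_{z_2},\partial_{z_1})$ and
$p\wedge q:=p_1q_2-p_2q_1$ we have
\begin{equation}\label{defB}
B_r=\frac12\sum_{p+q=r}c(p,q)\,\omega_p\omega_q,\qquad
c(p,q):=(p\wedge q)\Bigl(\frac1{|q|^2}-\frac1{|p|^2}\Bigr).
\end{equation}
The coefficient $c$ is symmetric and vanishes on collinear pairs. In particular
$B_r$ does not contain $\omega_{\pm r}$. For fixed $r$ we have
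$c(p,r-p)=O(|p|^{-2})$, and distinct monomials in \eqref{defB} are orthonormal.
So the series converges unconditionally in every $L^s(\mu)$, $s<\infty$.

Put $\Gamma_N:=\{q\in\Gamma_*\mid|q|\le N\}$. For $r\in\Gamma_N$ let $B_r^N$ be
the part of \eqref{defB} with $p,q\in\Gamma_N$, and for $r\notin\Gamma_N$ let
$B_r^N:=0$. For $\phi\in\cP$ define
$$
\cB\phi:=\sum_rB_r\,\partial_r\phi,\qquad
\cB^N\phi:=\sum_rB^N_r\,\partial_r\phi .
$$
Then $\cB^N\phi\to\cB\phi$ in $L^2(\mu)$.

If $g$ is an even, finitely supported function on $\Gamma_*$, symmetrization
gives
\begin{equation}\label{flux}
\cB\Bigl(\frac12\sum_q g_q\frac{|\omega_q|^2}{|q|^2}\Bigr)
=\frac16\sum_{p+q+r=0}\tau(p,q,r)\,\omega_p\omega_q\omega_r,
\end{equation}
where $\tau$ is the symmetric function
$$
\tau(p,q,r)=\frac{p\wedge q}{|p|^2|q|^2|r|^2}
\Bigl[(g_p-g_q)(|q|^2-|r|^2)+(g_r-g_q)(|p|^2-|q|^2)\Bigr].
$$
The same holds for $\cB^N$, with $p,q,r\in\Gamma_N$. Taking $g_q=1$ and
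$g_q=|q|^2$ on $\Gamma_N$, we recover the conservation of the truncated energy
and enstrophy by $\cB^N$. Being also divergence free, the field $\cB^N$ has a
global flow which preserves $\mu$.

\subsection{The Operator $\cS$.}

The generator of the noise is
\begin{align*}
\cS&:=-\gamma R_k^2&&\text{for the phase noise;}\\
\cS&:=\gamma(2\partial_k\partial_{-k}-\omega_k\partial_k-\omega_{-k}\partial_{-k})
&&\text{for the heat bath.}
\end{align*}
In both cases $\cS$ is symmetric in $L^2(\mu)$ and
\begin{equation}\label{range}
R_k\cP\subseteq\cS\cP\qquad\text{if }\gamma>0.
\end{equation}
For the phase noise this is clear. For the heat bath $\cS$ is an
Ornstein--Uhlenbeck operator in $\omega_k$. By the Hermite expansion, $\cS\cP$
then consists of all the polynomials whose integral in $\omega_k$, the other
variables being fixed, is zero.

\section{Weak Formulation.}

\begin{Problem}\label{P}
Given $k\in\Gamma_*$ and $\gamma\ge0$, to find a probability $\mathbb P$ on
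$C(\mathbb R,\cX)$, invariant under time shifts, such that $\omega(t)$ has law
$\mu$ and such that, for all $\phi\in\cP$ and $s<t$, the variables
\begin{align*}
M_{s,t}&:=\phi(\omega(t))-\phi(\omega(s))-\int_s^t(\cS+\cB)\phi(\omega(r))\,dr,\\
\widehat M_{s,t}&:=\phi(\omega(s))-\phi(\omega(t))-\int_s^t(\cS-\cB)\phi(\omega(r))\,dr
\end{align*}
satisfy
\begin{align}
\EE[M_{s,t}\mid\omega(r),\,r\le s]&=0,\label{forward}\\
\EE[\widehat M_{s,t}\mid\omega(r),\,r\ge t]&=0.\label{backward}
\end{align}
\end{Problem}

By a \emph{stationary solution} we mean a solution of Problem \ref{P}.
Condition \eqref{forward} is the martingale form of the equation. Condition
\eqref{backward} says that reversing time changes the sign of the transport term
and nothing else. Neither uniqueness nor the Markov property is required.

The time shifts define a strongly continuous unitary group $U_t$ on
$L^2(\mathbb P)$. The map
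$$
F\mapsto F^\circ:=F(\omega(0))
$$
is an isometry from $L^2(\mu)$ into $L^2(\mathbb P)$, and
$F(\omega(t))=U_tF^\circ$. In particular the integrals in Problem \ref{P} are
integrals of continuous $L^2(\mathbb P)$-valued functions.

\section{Existence.}

For $N\ge|k|$ consider the system with $B^N$ in the place of $B$. It is a
finite-dimensional stochastic differential equation, the modes outside
$\Gamma_N$ being frozen. Since $\cB^N$ conserves the truncated enstrophy,
neither this equation nor the one with $-B^N$ explodes. Their generators
$\cS+\cB^N$ and $\cS-\cB^N$ are adjoint with respect to $\mu$. Hence there is a
stationary Markov process $\omega^N(t)$, $t\in\mathbb R$, with law $\mu$ at each
time, which satisfies \eqref{forward} and \eqref{backward} with $\cB^N$ in the
place of $\cB$. We call it the \emph{Galerkin approximation}.

\begin{Theorem}\label{exist}
The laws of the processes $\omega^N$ are tight on $C(\mathbb R,\cX)$, and every
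limit point is a stationary solution. Along a converging subsequence,
\begin{equation}\label{twopoint}
\EE\bigl[F(\omega^N(s))\,G(\omega^N(t))\bigr]\to
\EE\bigl[F(\omega(s))\,G(\omega(t))\bigr],\qquad F,G\in L^2(\mu).
\end{equation}
\end{Theorem}

\begin{proof}
The functions $B_q^N$ are bounded in $L^4(\mu)$ uniformly in $N$. By
stationarity and the Burkholder inequality,
$$
\EE|\omega^N_q(t)-\omega^N_q(s)|^4\le C_q|t-s|^2,\qquad|t-s|\le1 .
$$
Tightness follows from Kolmogorov's criterion. A limit point is shift invariant
and has law $\mu$ at each time.

All the one-time laws are equal to $\mu$, and bounded continuous functions are
dense in $L^2(\mu)$. This gives \eqref{twopoint}. In the same way
$$
\EE[F(\omega^N(r))\Psi(\omega^N)]\to\EE[F(\omega(r))\Psi(\omega)]
$$
for $F\in L^2(\mu)$ and every bounded continuous function $\Psi$ of the path.
Since $\cB^N\phi\to\cB\phi$ in $L^2(\mu)$, conditions \eqref{forward} and
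\eqref{backward} pass to the limit.
\end{proof}

\section{Conservation of Energy.}

\begin{Proposition}\label{conserve}
For the phase noise, every stationary solution satisfies
$\cE(\omega(t))=\cE(\omega(0))$ almost surely, for each $t$.
\end{Proposition}

\begin{proof}
Take a smooth function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on
$[4,\infty[$. Put $g_q:=\chi(|q|^2/N^2)$ and
$\phi_N:=\frac12\sum g_q|q|^{-2}(|\omega_q|^2-1)$. Then $\cS\phi_N=0$ and
$\phi_N\to\cE$ in $L^2(\mu)$.

We estimate \eqref{flux}. Let $p+q+r=0$ and $|p|\le|q|\le|r|$. Then
$|r|^2-|q|^2\le3|p||q|$. Since $s\chi'(s)$ is bounded,
$|g_r-g_q|\le C(|r|^2-|q|^2)/|q|^2$. So the square bracket in $\tau$ is at most
$C|p||q|$ in modulus, and $|\tau|\le C|r|^{-2}$. Moreover $\tau=0$ unless
$|r|>N$ and $|p|<2N$. The monomials with $\tau\ne0$ which belong to distinct
unordered triples are orthonormal. Therefore
$$
\|\cB\phi_N\|^2_{L^2(\mu)}\le CN^2\sum_{|r|>N}|r|^{-4}\le C .
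$$
Each coefficient $\tau(p,q,r)$ vanishes for large $N$, so $\cB\phi_N\to0$ weakly
in $L^2(\mu)$. Then $\int_s^t\cB\phi_N(\omega(r))\,dr\to0$ weakly in
$L^2(\mathbb P)$, and \eqref{forward} shows that $\cE(\omega(t))$ is a
martingale. Hence
$$
\EE|\cE(\omega(t))-\cE(\omega(s))|^2=\EE\,\cE(\omega(t))^2-\EE\,\cE(\omega(s))^2=0.
\qedhere
$$
\end{proof}

\chapter{Saturation from One Mode.}\label{Ch:Sat}

\section{Stable Subspaces. Free Modes.}

\begin{Definition}
A closed subspace $\cN\subseteq L^2(\mu)$ is {\bf stable} if $\cB\phi\in\cN$ for
every $\phi\in\cN\cap\cP$. A mode $q\in\Gamma_*$ is {\bf free} for $\cN$ if
$R_q\cP\subseteq\cN$.
\end{Definition}

We write $\cN^\bot$ for the set of $h\in L^2(\mu)$ such that $\int hF\,d\mu=0$
for all $F\in\cN$. A function belongs to $\cN$ if and only if it is annihilated
by $\cN^\bot$. This chapter is devoted to the following result.

\begin{Theorem}\label{sat}
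Let $\cN$ be a stable subspace with at least one free mode. Then every
$h\in\cN^\bot$ is a function of $\cE$.
\end{Theorem}

From now on $\cN$ is stable and $k$ is free. We put $I:=|\omega_k|^2$ and denote
by $\cQ\subset\cP$ the algebra of polynomials in $I$ and in the $\omega_q$,
$q\ne\pm k$. It is the span of the monomials of $k$-weight zero. We write
$\partial_I$ for the derivative in $I$ on $\cQ$.

\section{Admissible Operators.}

\begin{Definition}
A linear map $T:\cQ\to L^2(\mu)$ is {\bf admissible} if $T(I\cQ)\subseteq\cN$.
A {\bf first order operator} is a map $T=X+v$, where $X:\cQ\to\cQ$ is a
derivation and $v\in\cQ$ acts by multiplication.
\end{Definition}

The factor $I$ keeps the test functions away from the boundary $I=0$. The next
lemma shows that its power is irrelevant.

\begin{Lemma}\label{power}
Let $T=X+v$ be a first order operator with $T(I^2\cQ)\subseteq\cN$. Then $T$ is
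admissible. If in addition $XI=0$, then $T\cQ\subseteq\cN$.
\end{Lemma}

\begin{proof}
Fix $h\in\cN^\bot$ and $f\in\cQ$, and put
$$
\Phi(s):=\int h\,e^{-sI}\,(Tf-s\,f\,XI)\,d\mu .
$$
The product of $e^{I/4}$ with any polynomial is in $L^2(\mu)$, so $\Phi$ is
holomorphic for $\operatorname{Re}s>-\frac14$. We have
$\Phi^{(j)}(0)=(-1)^j\int h\,T(I^jf)\,d\mu$, which vanishes for $j\ge2$. Thus
$\Phi$ is affine. If $f\in I\cQ$, or if $XI=0$, dominated convergence gives
$\Phi(s)\to0$ as $s\to+\infty$, because $sIe^{-sI}$ is bounded and tends to zero.
Hence $\int h\,Tf\,d\mu=\Phi(0)=0$.
\end{proof}

\begin{Corollary}\label{lie}
The commutator of two admissible first order operators is an admissible first
order operator.
\end{Corollary}

\begin{proof}
A first order operator maps $I^2\cQ$ into $I\cQ$. So the commutator maps
$I^2\cQ$ into $\cN$, and Lemma \ref{power} applies.
\end{proof}

\section{The Fields $Y_+$ and $Y_-$.}

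We use coordinates adapted to $k$:
$$
x(q):=\frac{q\cdot k}{|k|^2},\qquad y(q):=\frac{q\wedge k}{|k|^2},\qquad
A(q):=1-\frac{|k|^2}{|q|^2}=1-\frac1{x(q)^2+y(q)^2}.
$$
Adding $k$ to $q$ adds $1$ to $x$ and does not change $y$. The values of $y$ on
$\Gamma$ form a discrete subgroup of $\mathbb R$. Let
$\Gamma':=\{q\in\Gamma\mid y(q)\ne0\}$ be the set of modes not collinear with
$k$. By \eqref{defB}, for $q\in\Gamma'$,
\begin{equation}\label{coef}
c(k,q)=y(q)A(q),\qquad c(q,-q-k)=y(q)\bigl(A(q+k)-A(q)\bigr).
\end{equation}

\begin{Lemma}\label{Yadm}
The maps $Y_\pm:\cQ\to L^2(\mu)$ given by
$$
Y_\pm:=\pm\sum_{q\in\Gamma'}y(q)A(q)\,\omega_q\,\partial_{q\pm k}+B_{\mp k}\,\partial_I
$$
are admissible.
\end{Lemma}

\begin{proof}
Let $g\in\cQ$ and $\phi:=\omega_{-k}g$. This polynomial has $k$-weight $-1$. So
$\phi\in\cN$, and $\cB\phi\in\cN$ by stability. The polynomial $\cB^N\phi$
differs from its part of $k$-weight zero by an element of $R_k\cP\subseteq\cN$.
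As $N\to\infty$ that part converges in $L^2(\mu)$ to
$$
\sum_{q\in\Gamma'}c(k,q)\,\omega_k\omega_q\,\partial_{q+k}\phi
+B_{-k}\,\partial_{-k}\phi=Y_+(Ig),
$$
where we used $\partial_{-k}(\omega_{-k}g)=\partial_I(Ig)$. Hence
$Y_+(Ig)\in\cN$. For $Y_-$ take $\phi:=\omega_kg$.
\end{proof}

To compute brackets we introduce, for $q\in\Gamma'$, the first order operators
\begin{equation}\label{defZ}
Z_q:=\partial_q-\bigl(1-A(q)\bigr)\omega_{-q}\,\partial_I,\qquad
Z_q^*:=A(q)\,\omega_{-q}-Z_q .
\end{equation}
The field $Z_q$ translates the mode $q$ and takes the energy needed for this from
the mode $k$. The operator $Z^*_q$ is its formal transpose with respect to
$\mu$. Our aim is to prove that every $Z_q^*$ is admissible.

For $p,q\in\Gamma'$ we have $Z_q\omega_p=\delta_{pq}$ and $[Z_p,Z_q]=0$. Therefore
\begin{equation}\label{weyl}
[\omega_pZ_q,\,\omega_{p'}Z_{q'}]
=\delta_{qp'}\,\omega_pZ_{q'}-\delta_{pq'}\,\omega_{p'}Z_q .
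\end{equation}

Call a set $L\subseteq\Gamma'$ \emph{symmetric} if it is invariant under
$q\mapsto-q-k$. For a finite symmetric set $L$ define the derivations
$$
Y_+^L:=\sum_{q\in L}y(q)A(q)\,\omega_qZ_{q+k},\qquad
Y_-^L:=-\sum_{q\in L}y(q)A(q+k)\,\omega_{q+k}Z_q .
$$
They are complex conjugates of each other, and so are $Y_+$ and $Y_-$. If we
average the terms $q$ and $-q-k$ and use \eqref{coef}, we find that the
coefficient of $\partial_I$ in $Y_+^L$ is
$$
-\sum_{q\in L}y(q)A(q)\bigl(1-A(q+k)\bigr)\omega_q\omega_{-q-k}
=\frac12\sum_{q\in L}c(q,-q-k)\,\omega_q\omega_{-q-k}=:B^L_{-k}.
$$
This is a partial sum of $B_{-k}$. Hence, as $L$ increases to $\Gamma'$,
\begin{equation}\label{Yconv}
Y_\pm^Lf\to Y_\pm f\quad\text{in }L^s(\mu),\qquad f\in\cQ,\ s<\infty .
\end{equation}
We set $Y_\pm^{\Gamma'}:=Y_\pm$.

\section{Diagonal Brackets. Extraction.}

In this section we extract from $Y_\pm$ admissible fields with finitely many
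terms. The use of the diagonal bracket of two opposite modes for this purpose
comes from \cite{bps}; see also \cite[Lemma 3.6]{lll}. In those works many wave
vectors are available, whereas we have only one.

For an odd function $b:\Gamma'\to\mathbb R$ put
$$
D_b:=\sum_{p\in\Gamma'}b(p)\,\omega_p\partial_p .
$$
Every monomial of $\cQ$ is an eigenvector of $D_b$, and we call the eigenvalue
its \emph{$b$-weight}. If $D_b$ is admissible then, by Lemma \ref{power}, all the
monomials of $\cQ$ with nonzero $b$-weight are in $\cN$.

For a symmetric set $L$ put
$$
\kappa(q):=y(q)^2A(q)A(q+k),\qquad\kappa_L:=\kappa\,\mathbf 1_L,\qquad
\beta_L(p):=\kappa_L(p-k)-\kappa_L(p),
$$
and $\beta:=\beta_{\Gamma'}$. Since $\kappa_L(-q-k)=\kappa_L(q)$, the function
$\beta_L$ is odd. For finite $L$, formula \eqref{weyl} gives
\begin{equation}\label{diag}
[Y_+^L,Y_-^L]=\sum_p\beta_L(p)\,\omega_pZ_p=D_{\beta_L},
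\end{equation}
where the terms with $\partial_I$ cancel because $\beta_L$ is odd.

\begin{Lemma}\label{Dadm}
The derivation $D_\beta$ is admissible.
\end{Lemma}

\begin{proof}
Let $f\in I^2\cQ$. For every large finite symmetric $L$ we have, by
\eqref{diag},
$$
D_\beta f=Y_+^LY_-^Lf-Y_-^LY_+^Lf .
$$
The coefficients of $Y_-^L$ contain only the variables $\omega_{q+k}$ with
$q\in L$.\footnote{Note that $\omega_{-q}=\omega_{q'+k}$ with $q'=-q-k\in L$.}
The field $Y_+-Y_+^L$ differentiates only in $I$ and in the variables
$\omega_{q+k}$ with $q\in\Gamma'\setminus L$. For large $L$ the polynomial $f$
does not contain the latter. Hence
$$
(Y_+-Y_+^L)\,Y_-^Lf=(B_{-k}-B_{-k}^L)\;Y_-^L\partial_If .
$$
The first factor tends to zero in $L^4(\mu)$ and, by \eqref{Yconv}, the second is
bounded in $L^4(\mu)$. Now $Y_-^Lf\in I\cQ$, so $Y_+Y_-^Lf\in\cN$ by Lemma
\ref{Yadm}. Thus the distance from $Y_+^LY_-^Lf$ to $\cN$ tends to zero. The
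conjugate computation gives the same for $Y_-^LY_+^Lf$. So $D_\beta f\in\cN$, and
we conclude by Lemma \ref{power}.
\end{proof}

\begin{Lemma}[Extraction]\label{extract}
Let $L$ be a finite symmetric set or $L=\Gamma'$, and let $b$ be odd. Suppose
that $Y_\pm^L$ and $D_b$ are admissible. Let $\lambda\in\mathbb R$ be such that
$$
L':=\{q\in L\mid b(q)-b(q+k)=\lambda\}
$$
is finite. Then $L'$ is symmetric and $Y_\pm^{L'}$ are admissible.
\end{Lemma}

\begin{proof}
The set $L'$ is symmetric because $b$ is odd. Let $f\in I\cQ$ be a monomial of
$b$-weight $w$, and let $K\subseteq L$ be a finite symmetric set containing $L'$.
The term of index $q$ in $Y_\pm^Kf$ has $b$-weight $w\pm(b(q)-b(q+k))$.

If $w\pm\lambda\ne0$, then $Y_\pm^{L'}f$ has nonzero $b$-weight and is in $\cN$.
If $w\pm\lambda=0$, then all the terms with $q\notin L'$ have nonzero
$b$-weight, so $Y_\pm^Kf-Y_\pm^{L'}f\in\cN$. We take $K=L$ if $L$ is finite, and
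use \eqref{Yconv} otherwise. Since $Y_\pm^Lf\in\cN$, we obtain
$Y_\pm^{L'}f\in\cN$.
\end{proof}

Fix $a\in\Gamma'$ and put $a_n:=a+nk$, $\eta:=y(a)$ and
$$
L_n:=\bigl\{q\in\Gamma'\;\big|\;|y(q)|=|\eta|,\
|x(q)+\tfrac12|=|x(a_n)+\tfrac12|\bigr\}.
$$
This symmetric set has at most four elements.

\begin{Proposition}\label{isolate}
For all large $n$ the field $Y_+^{L_n}$ is admissible.
\end{Proposition}

\begin{proof}
We apply Lemma \ref{extract} twice.

{\sc First extraction.} Put
$$
\theta(q):=\beta(q)-\beta(q+k)=\kappa(q-k)-2\kappa(q)+\kappa(q+k).
$$
This is the second difference, in $x$, of the rational function
$$
\kappa(x,y)=y^2\Bigl(1-\frac1{x^2+y^2}\Bigr)\Bigl(1-\frac1{(x+1)^2+y^2}\Bigr).
$$
At infinity $\partial_x^2\kappa=O\bigl((x^2+y^2)^{-1}\bigr)$, so $\theta(q)\to0$
as $|q|\to\infty$. Both $\kappa$ and $\theta$ depend only on $|x+\frac12|$ and
$|y|$. As $x\to+\infty$ we have $\theta(x,\eta)\sim-12\eta^2x^{-4}$. Being
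rational, $\theta(\cdot,\eta)$ is therefore nonzero and strictly monotone for
large $x$.

For large $n$ it follows that $\theta_n:=\theta(a_n)\ne0$, and that the set
$$
K_n:=\{q\in\Gamma'\mid\theta(q)=\theta_n\}
$$
is finite. By Lemmas \ref{Yadm}, \ref{Dadm} and \ref{extract}, the fields
$Y_\pm^{K_n}$ are admissible. On a bounded set $\theta$ takes finitely many
values, while $0\ne\theta_n\to0$. Hence
\begin{equation}\label{far}
\min_{q\in K_n}|q|\to\infty .
\end{equation}
Together with the monotonicity this gives, for large $n$,
\begin{equation}\label{sameline}
\{q\in K_n\mid|y(q)|=|\eta|\}=L_n .
\end{equation}

{\sc Second extraction.} Let $b:=\beta_{K_n}$. By \eqref{diag} and Corollary
\ref{lie}, $D_b$ is admissible. For $q\in K_n$ we have
$$
\sigma_n(q):=b(q+k)-b(q)=2\kappa(q)-\kappa_{K_n}(q-k)-\kappa_{K_n}(q+k).
$$
If $q\in L_n$ and $n$ is large, then $q\pm k\notin K_n$ by \eqref{sameline}. So
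$\sigma_n=2\kappa(a_n)$ on $L_n$, and this number tends to $2\eta^2$. By Lemma
\ref{extract} it remains to show that, for large $n$, the function $\sigma_n$ does
not take this value on $K_n\setminus L_n$.

Suppose that it does at points $q^n\in K_n\setminus L_n$, along a subsequence. We
may assume that the number $j\in\{0,1,2\}$ of those points $q^n\pm k$ which lie
in $K_n$ does not depend on $n$. If $j=2$, then $\sigma_n(q^n)=-\theta_n\to0$,
a contradiction. If $j\le1$, then \eqref{far} gives
$$
\sigma_n(q^n)=y(q^n)^2\,\bigl(2-j+o(1)\bigr),
$$
so $y(q^n)^2\to2\eta^2/(2-j)$. The numbers $y(q^n)$ and $\eta$ lie in a discrete
subgroup of $\mathbb R$. Hence, for large $n$, either $|y(q^n)|=|\eta|$ or
$|y(q^n)|=\sqrt2\,|\eta|$. The first equality contradicts \eqref{sameline}. The
second is impossible because $\sqrt2$ is irrational.
\end{proof}

\section{Directions Coming from Infinity.}

We now join a given mode to a very distant one by a single admissible field, and
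let the distant mode go to infinity. This is an infinitesimal form of Mautner's
argument \cite{mau}.

\begin{Proposition}\label{distant}
For every $q\in\Gamma'$ the operators $Z^*_{q-nk}$ and $Z^*_{q+nk}$ are
admissible for all large $n$.
\end{Proposition}

\begin{proof}
The mode $-k$ is free as well. Replacing $k$ by $-k$ changes neither the
operators \eqref{defZ} nor the notion of admissibility. So it suffices to treat
$Z^*_{q-nk}$. By Proposition \ref{isolate}, applied to $-q$, this reduces to the
following claim: \emph{if $x(a)>1$ and $Y_+^{L_n}$ is admissible for all
$n\ge0$, then $Z^*_{-a}$ is admissible.}

Let $P:=\{p\in\Gamma'\mid x(p)=x(a),\ |y(p)|=|\eta|\}$. This set consists of $a$
and at most one other point. For $p\in P$ put $p_n:=p+nk$ and
$\epsilon_p:=y(p)/\eta=\pm1$. The points $\pm p_n$, with $p\in P$ and $n\ge0$,
are all distinct. The number $A_n:=A(p_n)$ does not depend on $p$, is positive,
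and tends to $1$. For $0\le i<j$ define
$$
J_{i,j}(p):=A_i\,\omega_{p_i}Z_{p_j}-A_j\,\omega_{-p_j}Z_{-p_i}.
$$
Since $L_n=\{p_n,\,-p_{n+1}\mid p\in P\}$, we have
$$
Y_+^{L_n}=\eta\sum_{p\in P}\epsilon_p\,J_{n,n+1}(p).
$$
By \eqref{weyl}, for $n\ge1$,
$$
[J_{0,n}(p),\,J_{n,n+1}(p')]=\delta_{pp'}\,A_n\,J_{0,n+1}(p).
$$
By induction and Corollary \ref{lie}, all the derivations
$$
T_n:=\sum_{p\in P}\epsilon_p^n\,J_{0,n}(p),\qquad n\ge1,
$$
are admissible.

Fix $f\in I\cQ$, and take $n$ so large that $f$ does not contain the variables
$\omega_{\pm p_n}$. Then $\cN$ contains
\begin{equation}\label{test}
T_n(\omega_{a_n}f)=A_0\,\omega_af-\sum_{p\in P}\epsilon_p^n\,\omega_{a_n}\omega_{-p_n}
\Bigl[A_0(1-A_n)\,\omega_p\,\partial_If+A_n\,Z_{-p}f\Bigr].
\end{equation}
For a fixed polynomial $G$ and large $n$, the functions
$(\omega_{a_n}\omega_{-p_n}-\delta_{ap})\,G$ are pairwise orthogonal and have the
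same norm. So they tend weakly to zero. Since $A_n\to1$ and $\epsilon_a=1$, the
function \eqref{test} converges weakly to
$A_0\omega_af-Z_{-a}f=Z^*_{-a}f$. A closed subspace is weakly closed, so
$Z^*_{-a}f\in\cN$.
\end{proof}

\section{All Modes Are Free.}

\begin{Proposition}\label{allZ}
The operator $Z_q^*$ is admissible for every $q\in\Gamma'$.
\end{Proposition}

\begin{proof}
Let $p\in\Gamma'$. For every finite symmetric $L$ containing $p$ and $p-k$,
$$
Y_\pm^L\,\omega_{-p}=\mp y(p)A(p\pm k)\,\omega_{-(p\pm k)},\qquad
[Y_\pm^L,Z_p]=\mp y(p)A(p)\,Z_{p\pm k}.
$$
Consequently
$$
[Y_\pm^L,\,Z_p^*]=\mp\,y(p)A(p)\,Z^*_{p\pm k}.
$$
Suppose that $Z_p^*$ is admissible and let $f\in I^2\cQ$. Then
$Z_p^*Y_\pm^Lf\in\cN$. By \eqref{Yconv} and Lemma \ref{Yadm}, $Y_\pm^LZ_p^*f$
converges to $Y_\pm Z_p^*f\in\cN$. By Lemma \ref{power} we obtain:
\begin{equation}\label{step}
\text{if $Z_p^*$ is admissible and $A(p)\ne0$, then $Z^*_{p\pm k}$ are admissible.}
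\end{equation}

Now fix $q\in\Gamma'$. A zero of $A$ in $q+\mathbb Zk$ satisfies $x^2+y^2=1$ and
$y\ne0$, so $|x|<1$. Thus $A$ cannot vanish both at a point $q-nk$ and at a point
$q+n'k$ with $n,n'\ge1$. On one of these two half-lines $A$ has no zeros. We
start far away on it, by Proposition \ref{distant}, and reach $q$ by
\eqref{step}.
\end{proof}

\begin{Corollary}\label{allfree}
Every mode of $\Gamma_*$ is free.
\end{Corollary}

\begin{proof}
Let $q\in\Gamma'$. For $f\in I\cQ$ we have
$$
R_qf=Z^*_{-q}(\omega_{-q}f)-Z_q^*(\omega_qf)\in\cN .
$$
Since $R_qI=0$, Lemma \ref{power} gives $R_q\cQ\subseteq\cN$. A monomial which is
not in $\cQ$ has nonzero $k$-weight, so it is in $\cN$ together with its image by
$R_q$. Thus $q$ is free.

We have shown that a mode which is not collinear with some free mode is itself
free. The modes collinear with $k$ are not collinear with $q$, so they are free
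too.
\end{proof}

\section{Proof of Theorem \ref{sat}.}

Enumerate the pairs of modes as $\pm q_1,\pm q_2,\dots$, with $q_1$ and $q_2$ not
collinear. Put
$$
\lambda_j:=|q_j|^2,\qquad v_j:=\frac{|\omega_{q_j}|^2}{\lambda_j},\qquad
\cE_n:=\sum_{j\le n}\Bigl(v_j-\frac1{\lambda_j}\Bigr).
$$
The $v_j$ are independent exponential variables with rates $\lambda_j$, and
$\cE_n\to\cE$ almost everywhere. In this section $\EE$ refers to $\mu$.

Let $h\in\cN^\bot$. By Corollary \ref{allfree}, $h$ annihilates every monomial
which is not a monomial in the $v_j$. So $h$ and $\EE[h\mid v_1,v_2,\dots]$ have
the same integral against every polynomial, and $h$ is a function of the $v_j$.
For $n\ge2$ put $h_n:=\EE[h\mid v_1,\dots,v_n]$. Then $h_n\to h$ in $L^2(\mu)$.

{\sc Finitely many modes.} Let $i,j\le n$ be such that $q_i$ and $q_j$ are not
collinear. By Corollary \ref{allfree} we may apply Proposition \ref{allZ} with
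$k=q_i$ and $q=q_j$. Write $\delta:=\partial/\partial v_j-\partial/\partial v_i$.
For a polynomial $g$ in $v=(v_1,\dots,v_n)$, definition \eqref{defZ} gives
$$
Z_q^*(\omega_qv_ig)=(\lambda_j-\lambda_i-\delta)(v_iv_jg)
=-e^{\lambda\cdot v}\,\delta\bigl(e^{-\lambda\cdot v}v_iv_jg\bigr).
$$
This function is in $\cN$, so
\begin{equation}\label{weakeq}
\int_{]0,\infty[^n}h_n\;\delta\bigl(e^{-\lambda\cdot v}v_iv_jg\bigr)\,dv=0 .
\end{equation}
For $g=e^{\zeta\cdot v}$ the left-hand side is holomorphic in the region
$|\operatorname{Re}\zeta_l|<\lambda_l/2$, $l\le n$, and all its derivatives
vanish at $\zeta=0$. Hence it vanishes for $\zeta\in i\mathbb R^n$. By Fourier
inversion \eqref{weakeq} holds for all $g\in C_c^\infty(\mathbb R^n)$.

Therefore $\partial h_n/\partial v_i=\partial h_n/\partial v_j$ in the
distribution sense on $]0,\infty[^n$. If $q_i$ and $q_j$ are collinear we get the
same equality by comparing both with $q_1$ or with $q_2$. The sections of the
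orthant by the hyperplanes $\sum v_l=\text{const}$ are convex. Hence $h_n$ is a
function of $\cE_n$. It follows that, for every $n$, the limit $h$ is measurable
with respect to
$$
\mathcal G_n:=\sigma(\cE_n,\,v_{n+1},\,v_{n+2},\,\dots).
$$

{\sc The limit.} Let $F$ be a bounded function of $v_1,\dots,v_m$, and let
$n\ge m+2$. By the independence of $v_{m+1}$ and $v_{m+2}$ from the other
variables,
$$
\bigl|\EE[Fe^{i\xi\cE_n}]\bigr|\le\frac{C}{1+\xi^2},\qquad\xi\in\mathbb R,
$$
with $C$ independent of $n$. Moreover
$\EE[Fe^{i\xi\cE_n}]\to\EE[Fe^{i\xi\cE}]$. So the image of the measure $F\mu$
under $\cE_n$ has a continuous density $\rho^F_n$, which converges uniformly to
the density $\rho^F$ of its image under $\cE$. The same holds with the constant
$1$ in the place of $F$, and $\rho^1(\cE)>0$ almost everywhere. Thus
$$
\EE[F\mid\mathcal G_n]=\EE[F\mid\cE_n]=\frac{\rho_n^F(\cE_n)}{\rho_n^1(\cE_n)}
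\longrightarrow\frac{\rho^F(\cE)}{\rho^1(\cE)}=\EE[F\mid\cE]
$$
almost everywhere and boundedly. Consequently
$$
\EE[hF]=\lim_{n\to\infty}\EE\bigl[h\,\EE[F\mid\mathcal G_n]\bigr]
=\EE\bigl[\EE[h\mid\cE]\,F\bigr].
$$
Since $m$ and $F$ are arbitrary, $h=\EE[h\mid\cE]$. This ends the proof of
Theorem \ref{sat}.\qed

\begin{Corollary}\label{density}
Let $h\in L^2(\mu)$ satisfy $\int h\,\cB\phi\,d\mu=0$ for all $\phi\in\cP$. If
$h$ is invariant under the rotation of the phase of one mode, then $h$ is a
function of $\cE$.
\end{Corollary}

\begin{proof}
Apply Theorem \ref{sat} to $\cN:=\{F\mid\int hF\,d\mu=0\}$.
\end{proof}

\chapter{Ergodicity and Mixing.}\label{Ch:Mix}

In this chapter $\gamma>0$, and $\mathbb P$ is any stationary solution.

\section{Observables with Absolutely Continuous Spectrum.}

Recall that the \emph{spectral measure} of $G\in L^2(\mathbb P)$ is the finite
measure on $\mathbb R$ whose Fourier transform is
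$t\mapsto\EE[\overline G\,U_tG]$. By the spectral theorem, the vectors with
absolutely continuous spectral measure form a closed subspace
$\mathcal H_{ac}$, invariant under $U_t$. By the Riemann--Lebesgue Lemma,
$U_tG\to0$ weakly as $|t|\to\infty$ for every $G\in\mathcal H_{ac}$. We put
$$
\cN_{ac}:=\{F\in L^2(\mu)\mid F^\circ\in\mathcal H_{ac}\}.
$$

\begin{Lemma}\label{ac}
The subspace $\cN_{ac}$ is stable and contains $\cS\cP$.
\end{Lemma}

\begin{proof}
It is closed because $F\mapsto F^\circ$ is an isometry. Let $\phi\in\cP$ and
$t>0$. The variables $M_{0,t}$ and $\widehat M_{0,t}$ depend only on the path in
$[0,t]$. For $s\ge t$, condition \eqref{forward} shows that
$U_sM_{0,t}=M_{s,s+t}$ is orthogonal to $M_{0,t}$. Likewise \eqref{backward}
shows that $\widehat M_{0,t}$ is orthogonal to $U_s\widehat M_{0,t}$. So the
spectral measures of these two variables have compactly supported Fourier
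transforms, and both variables are in $\mathcal H_{ac}$. Now
\begin{align*}
2\int_0^tU_r(\cS\phi)^\circ\,dr&=-M_{0,t}-\widehat M_{0,t},\\
2\int_0^tU_r(\cB\phi)^\circ\,dr&=2(U_t\phi^\circ-\phi^\circ)-M_{0,t}+\widehat M_{0,t}.
\end{align*}
Divide by $2t$ and let $t\to0$. The first line gives $\cS\phi\in\cN_{ac}$. The
second gives $\cB\phi\in\cN_{ac}$ whenever $\phi\in\cN_{ac}$.
\end{proof}

\section{The Ergodic Theorem.}

For $F\in L^2(\mu)$ define its \emph{equilibrium value} $\Pi F\in L^2(\mu)$ by
\begin{align*}
\Pi F(\omega)&:=\int F\,d\mu_{\cE(\omega)}&&\text{for the phase noise;}\\
\Pi F(\omega)&:=\int F\,d\mu&&\text{for the heat bath.}
\end{align*}

\begin{Theorem}\label{main}
Let $k\in\Gamma_*$ and $\gamma>0$, and let $\mathbb P$ be a stationary solution,
for the phase noise or for the heat bath. Then for every $F\in L^2(\mu)$:
\begin{enumerate}
\item The spectral measure of $(F-\Pi F)(\omega(0))$ is absolutely continuous;
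\item For every $G\in L^2(\mathbb P)$,
$$
\lim_{|t|\to\infty}\EE\bigl[G\,F(\omega(t))\bigr]=\EE\bigl[G\,\Pi F(\omega(0))\bigr];
$$
\item Almost surely and in $L^2(\mathbb P)$,
$$
\lim_{T\to\infty}\frac1T\int_0^TF(\omega(t))\,dt=\Pi F(\omega(0)).
$$
\end{enumerate}
\end{Theorem}

\begin{proof}
By Lemma \ref{ac} and \eqref{range}, the mode $k$ is free for the stable subspace
$\cN_{ac}$. By Theorem \ref{sat}, every $h\in\cN_{ac}^\bot$ has the form
$h=f(\cE)$. For the phase noise it follows that $h$ annihilates $F-\Pi F$.

For the heat bath, $h$ also annihilates $\cS\cP$, so it does not depend on
$\omega_k$. Write $\cE=v+\cE'$, where $v=|\omega_k|^2/|k|^2$. The variable $v$ is
independent of the other modes and has a positive density on $]0,\infty[$. So for
almost every value $e$ of $\cE'$ the function $f$ is almost everywhere constant on
$]e,\infty[$. Any two such half-lines overlap, hence $h$ is constant. Again $h$
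annihilates $F-\Pi F$.

In both cases $F-\Pi F\in\cN_{ac}$, which is item 1. We have
$U_t(\Pi F)^\circ=(\Pi F)^\circ$; for the phase noise this is Proposition
\ref{conserve}. Since $U_t(F-\Pi F)^\circ\to0$ weakly, item 2 follows. By the
theorems of Birkhoff and von Neumann the time averages converge almost surely and
in $L^2(\mathbb P)$, and item 2 identifies the limit.
\end{proof}

\section{Return to Equilibrium.}

Let $\rho\in L^2(\mu)$ be a probability density. The probability
$\rho(\omega(0))\,\mathbb P$ satisfies \eqref{forward} for $0\le s<t$, so it is a
solution with initial law $\rho\mu$.

\begin{Corollary}
Under $\rho(\omega(0))\,\mathbb P$ the law of $\omega(t)$ converges, on every
Borel set, to $(\Pi\rho)\,\mu$. For the heat bath this limit is $\mu$. For the
phase noise it is the mixture of the measures $\mu_E$ given by the initial law of
the energy.
\end{Corollary}

\begin{proof}
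Take $G=\rho^\circ$ in item 2 of Theorem \ref{main}, and use
$\int\rho\,\Pi F\,d\mu=\int F\,\Pi\rho\,d\mu$.
\end{proof}

\begin{Remark}
Since $\Pi\omega_q=0$, the correlation
$\EE[\omega_q(t)\overline{\omega_q(0)}]$ of every Fourier mode tends to zero. The
proof gives no rate of decay.
\end{Remark}

\chapter{Galerkin Approximations. The Equation without Noise.}\label{Ch:Cor}

\section{Galerkin Approximations.}

For both noises, each Galerkin approximation has the additional first integral
$\sum_{q\in\Gamma_N}(1-|k|^2/|q|^2)|\omega_q|^2$. Its effect on a fixed
observable disappears as $N$ grows, and the time needed for averaging stays
bounded.

\begin{Proposition}
Let $\gamma>0$ and $F\in L^2(\mu)$. For every $\varepsilon>0$ there are $N_0$ and
$T_0$ such that
$$
\EE\Bigl|\frac1T\int_0^TF(\omega^N(t))\,dt-\Pi F(\omega^N(0))\Bigr|^2<\varepsilon
\qquad\text{for all }N\ge N_0,\ T\ge T_0 .
$$
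\end{Proposition}

\begin{proof}
For the phase noise the process $\omega^N$ conserves $\cE$. So in both cases we
may replace $F$ by $F-\Pi F$ and assume $\Pi F=0$. Let $V_N(T)$ be the $L^2$ norm
of $\int_0^TF(\omega^N(t))\,dt$. By stationarity and the triangle inequality,
$$
\frac{V_N(T)}T\le\frac{V_N(T_1)}{T_1}+\frac{T_1}T\,\|F\|_{L^2(\mu)},\qquad T,T_1>0 .
$$
Suppose that $V_{N_j}(T_j')/T_j'\ge\sqrt\varepsilon$ for some $N_j\to\infty$ and
$T_j'\to\infty$. By Theorem \ref{exist} we may assume that $\omega^{N_j}$
converges in law to a stationary solution. By \eqref{twopoint}, $V_{N_j}(T_1)$
converges to the corresponding norm $V(T_1)$ for that solution. Then
$V(T_1)/T_1\ge\sqrt\varepsilon$ for every $T_1$, which contradicts item 3 of
Theorem \ref{main}.
\end{proof}

\section{The Equation without Noise.}

\begin{Proposition}
Let $\mathbb P$ be a stationary solution with $\gamma=0$. The following are
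equivalent:
\begin{enumerate}
\item For every $F\in L^2(\mu)$ the time average of $F(\omega(t))$ is almost
surely $\int F\,d\mu_{\cE(\omega(0))}$;
\item There is one mode $k\in\Gamma_*$ such that every monomial of nonzero
$k$-weight has time average zero almost surely.
\end{enumerate}
\end{Proposition}

\begin{proof}
The rotation of a phase preserves $\mu$ and $\cE$, so item 1 implies item 2.
Conversely, let $\cN$ be the closed subspace of the functions in $L^2(\mu)$ with
time average zero. For $\phi\in\cP$ we have
$$
\int_0^T\cB\phi(\omega(t))\,dt=\phi(\omega(T))-\phi(\omega(0))-M_{0,T}.
$$
The increments of $M$ are stationary and orthogonal, so the right-hand side is
$O(\sqrt T)$ in $L^2(\mathbb P)$. Thus $\cB\cP\subseteq\cN$, and $\cN$ is stable.
Item 2 says that $k$ is free. By Theorem \ref{sat}, the subspace $\cN$ contains
$F-\int F\,d\mu_{\cE}$ for every $F\in L^2(\mu)$. Item 1 now follows from
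Proposition \ref{conserve}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{amm} A. Agazzi, J. C. Mattingly, O. Melikechi, \emph{Random Splitting of
Fluid Models: Ergodicity and Convergence}, arXiv:2201.06643, 2022.
\bibitem{as} A. A. Agrachev, A. V. Sarychev, \emph{Navier--Stokes Equations:
Controllability by Means of Low Modes Forcing}, J. Math. Fluid Mech. 7,
108--152, 2005.
\bibitem{ac} S. Albeverio, A. B. Cruzeiro, \emph{Global Flows with Invariant
(Gibbs) Measures for Euler and Navier--Stokes Two Dimensional Fluids}, Comm.
Math. Phys. 129, 431--444, 1990.
\bibitem{arh} S. Albeverio, M. Ribeiro de Faria, R. H{\o}egh-Krohn,
\emph{Stationary Measures for the Periodic Euler Flow in Two Dimensions},
J. Statist. Phys. 20, 585--595, 1979.
\bibitem{bfz} R. Bai, C. Feng, H. Zhao, \emph{Exponential Mixing for 2D
Stochastic Damped Euler Equation Driven by Bounded Noise}, arXiv:2606.29352,
2026.
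\bibitem{bps} J. Bedrossian, S. Punshon-Smith, \emph{Chaos in Stochastic 2d
Galerkin--Navier--Stokes}, Comm. Math. Phys. 405, 2024.
\bibitem{bv} F. Bouchet, A. Venaille, \emph{Statistical Mechanics of
Two-Dimensional and Geophysical Flows}, Phys. Rep. 515, 227--295, 2012.
\bibitem{cip} F. Cipriano, \emph{The Two-Dimensional Euler Equation: A
Statistical Study}, Comm. Math. Phys. 201, 139--154, 1999.
\bibitem{cgv} P. Constantin, N. Glatt-Holtz, V. Vicol, \emph{Unique Ergodicity
for Fractionally Dissipated, Stochastically Forced 2D Euler Equations}, Comm.
Math. Phys. 330, 819--857, 2014.
\bibitem{dpd} G. Da Prato, A. Debussche, \emph{Two-Dimensional Navier--Stokes
Equations Driven by a Space-Time White Noise}, J. Funct. Anal. 196, 180--210,
2002.
\bibitem{deb} A. Debussche, \emph{The 2D Navier--Stokes Equations Perturbed by a
Delta Correlated Noise}, in Probabilistic Methods in Fluids, World Scientific,
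2003.
\bibitem{em} W. E, J. C. Mattingly, \emph{Ergodicity for the Navier--Stokes
Equation with Degenerate Random Forcing: Finite-Dimensional Approximation},
Comm. Pure Appl. Math. 54, 1386--1402, 2001.
\bibitem{fla} F. Flandoli, \emph{Weak Vorticity Formulation of 2D Euler
Equations with White Noise Initial Condition}, Comm. Partial Differential
Equations 43, 1102--1149, 2018.
\bibitem{fl} F. Flandoli, D. Luo, \emph{Energy Conditional Measures and 2D
Turbulence}, arXiv:1902.10072, 2019.
\bibitem{ffl} J. Fritz, T. Funaki, J. L. Lebowitz, \emph{Stationary States of
Random Hamiltonian Systems}, Probab. Theory Related Fields 99, 211--236, 1994.
\bibitem{gj} M. Gubinelli, M. Jara, \emph{Regularization by Noise and Stochastic
Burgers Equations}, Stoch. Partial Differ. Equ. Anal. Comput. 1, 325--350, 2013.
\bibitem{hm} M. Hairer, J. C. Mattingly, \emph{Ergodicity of the 2D
Navier--Stokes Equations with Degenerate Stochastic Forcing}, Ann. of Math. 164,
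993--1032, 2006.
\bibitem{jan} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge Tracts in
Mathematics 129, Cambridge University Press, 1997.
\bibitem{kra} R. H. Kraichnan, \emph{Statistical Dynamics of Two-Dimensional
Flow}, J. Fluid Mech. 67, 155--175, 1975.
\bibitem{lll} Z. Lian, R. Liu, K. Lu, \emph{Unique Ergodicity for the Projective
Process of the 2D Navier--Stokes Equation with Nondegenerate Noise},
arXiv:2608.18075, 2026.
\bibitem{mau} F. I. Mautner, \emph{Geodesic Flows on Symmetric Riemann Spaces},
Ann. of Math. 65, 416--431, 1957.
\bibitem{ovy} S. Olla, S. R. S. Varadhan, H. T. Yau, \emph{Hydrodynamical Limit
for a Hamiltonian System with Weak Noise}, Comm. Math. Phys. 155, 523--560, 1993.
\end{thebibliography}
\end{document}
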